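\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\N}{\mathcal{N}_1}
\newcommand{\Nu}{\mathcal{N}^1}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Exc}{\operatorname{Exc}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\rk}{\operatorname{rk}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{nr}[thm]{}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[The Picard number of Gorenstein Fano threefolds]
{The Picard number of Gorenstein Fano threefolds with arbitrary singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an integral Gorenstein projective threefold with ample anticanonical
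sheaf. We prove that $\rho_X\leq 10$. No further hypothesis is made on the
singularities: $X$ need not be $\Q$-factorial, canonical, or normal. The same
bound holds for every normal threefold with an ample Cartier divisor $H$ such
that $-K_X-H$ is $\Q$-effective.

\noindent In every dimension at least $4$, the Picard number of Gorenstein Fano
varieties is unbounded.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a \emph{Gorenstein Fano variety}: an integral projective
Cohen--Macaulay variety whose dualizing sheaf is the inverse of an ample line
bundle. We do not ask $X$ to be normal. Write $\N(X)$ for the space of numerical
classes of real one-cycles and $\rho_X$ for its dimension. For a closed subset
$Z\subseteq X$, write $\N(Z,X)$ for the subspace spanned by the curves lying in
$Z$.

A smooth Fano threefold has $\rho_X\leq 10$, by the classification of Mori and
Mukai \cite{MM}. The bound is attained by the product of $\PP^1$ with a del Pezzo
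surface of degree one. We ask how singular $X$ can be before this bound fails.
Terminal Gorenstein singularities are allowed, because such threefolds can be
smoothed \cite[Theorem 11]{Nam} without changing the Picard number
\cite[Theorem 1.4]{JR2}. Canonical ones cannot always be smoothed. Adapting the
method of Casagrande \cite{Cas}, Della Noce obtained the following.

\begin{thm}[\cite{DN1}]\label{dn}
A $\Q$-factorial Gorenstein Fano threefold with isolated canonical singularities
has Picard number at most $10$.
\end{thm}

We show that the bound depends only on the presence of a suitable Cartier
polarization. Our main result has no hypothesis on singularities beyond
normality, and it does not require $K_X$ to be $\Q$-Cartier.

\begin{thm}\label{main}
Let $X$ be a normal projective threefold and $H$ an ample Cartier divisor on $X$.
Assume that $-K_X\sim_{\Q}H+\Delta$ for some effective $\Q$-divisor $\Delta$,
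possibly zero. Then $\rho_X\leq 10$.
\end{thm}

Taking for $\Delta$ the conductor of the normalization, we get a complete answer
for Gorenstein threefolds. They do not form a bounded family: already the cones
over polarized K3 surfaces have arbitrarily large degree.

\begin{thm}\label{gor}
Every Gorenstein Fano threefold $X$ satisfies $\rho_X\leq 10$. If $X$ is normal
and its singularities are not canonical, then $\rho_X\leq 2$. Both bounds are
attained.
\end{thm}

Dimension three is the last one in which such a statement can hold. In Example
\ref{example} we construct, for each $n\geq 4$, Gorenstein Fano $n$-folds of
arbitrarily large Picard number; they are normal if $n\geq 5$. What remains true
in every dimension is a Lefschetz property of the non-canonical locus.

\begin{thm}\label{lef}
Let $X$ be a Gorenstein Fano variety of any dimension. Let $N\subset X$ be the
closed set of points at which $X$ is not normal, or is normal but not canonical.
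If $N\neq\emptyset$, then $\codim\N(N,X)\leq 1$.
\end{thm}

Let us compare with earlier work. Gorenstein del Pezzo surfaces with arbitrary
singularities are classified in \cite{HW} and \cite{Reid}. Ishii \cite{Ish}
described the normal Gorenstein Fano threefolds for which $N$ is finite and
non-empty. Theorem \ref{lef} is modelled on a result of Fujita \cite{Fuj} on the
boundary of a smooth log Fano variety. Further bounds for the Picard number of
mildly singular Fano threefolds are in \cite{Nik}, \cite{DN2} and \cite{Liu}. For
toric Gorenstein Fano varieties of any dimension, the sharp bound without
$\Q$-factoriality was found recently by He and Nill \cite{HN}.

Canonical singularities which are neither isolated nor $\Q$-factorial present two
difficulties. Small contractions appear, and the surfaces produced by
Casagrande's method need not be $\Q$-Cartier. We contract divisors on a crepant
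model, as Prokhorov did in \cite{Pro1} to bound the degree. The new point is that
contracting a suitable surface which is \emph{not} $\Q$-Cartier on $X$ does not
lower the Picard number of the anticanonical model. The loci which obstruct this
operation give independent classes on an anticanonical K3 surface, and there is
not enough room for them when $\rho_X\geq 11$.

\medskip

Section \ref{s1} works in any dimension and proves Theorem \ref{lef}. Section
\ref{s2} prepares the three-dimensional tools. Theorem \ref{main} is proved in
Section \ref{s3}. Section \ref{s4} contains the proof of Theorem \ref{gor}, the
examples, and the questions which we leave open.

\medskip
\noindent\textbf{Notation and terminology}
\medskip

\noindent Varieties are integral and defined over $\mathbb{C}$. Our references
for the minimal model program are \cite{KM} and \cite{BCHM}.\\
$\Nu(X)$ is the dual of $\N(X)$. A class in $\Nu(X)$ is \emph{trivial on} a
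closed set $Z$ if it has degree zero on every curve in $Z$. These classes form a
space of dimension $\codim\N(Z,X)$.\\
For a nef divisor $H$ on $Y$ we set
\[
V(Y,H):=\{w\in\Nu(Y)\mid w\cdot C=0\text{ for every curve $C$ with }H\cdot C=0\}.
\]
A \emph{crepant model} of a variety $X$ with canonical singularities is a
projective birational morphism $\pi:Y\to X$ with $Y$ normal and $\Q$-factorial,
and $K_Y=\pi^*K_X$. It is a \emph{terminalization} if $Y$ is terminal. A
\emph{crepant divisor} is an exceptional divisor over $X$ of discrepancy zero.\\
A \emph{singular curve} of $Y$ is an irreducible curve contained in the singular
locus of $Y$. On a canonical threefold these are exactly the one-dimensional
centers of crepant divisors.\\
The pull-back of the polarization $H$ to a birational model is again called $H$.

\medskip
\noindent We use three standard facts.
\begin{enumerate}
\item[(F1)] Let $Y\to Z$ be a contraction, with $-(K_Y+B)$ relatively nef and
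big for some klt pair $(Y,B)$. A class which is trivial on the fibers is pulled
back from $Z$. This follows from the base point free theorem, and applies to all
the contractions for which we use it.
\item[(F2)] A $\Q$-factorial terminal Gorenstein threefold is locally factorial
\cite[Lemma 5.1]{Kaw}.
\item[(F3)] On a terminal threefold, a $K$-negative extremal contraction whose
exceptional locus lies in the Gorenstein locus is not small (\cite{Ben}; see
also \cite{DN1}).
\end{enumerate}

\section{A result on the non-canonical locus}\label{s1}

\begin{nr}\label{model}\textbf{A terminal model.}
Let $X$ be normal and projective, and let $\Delta\geq0$ be a $\Q$-divisor such
that $K_X+\Delta$ is $\Q$-Cartier. Let $\pi:Y\to X$ be a minimal model over $X$
of a resolution. Then $Y$ is $\Q$-factorial and terminal. Define $E$ by
\[
K_Y+E=\pi^*(K_X+\Delta).
\]
The divisor $-E$ is $\pi$-nef and $\pi_*E=\Delta$, so $E\geq0$ by the negativity
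lemma. The complement of $\pi(\Supp E)$ is the set of canonical points of $X$
outside $\Supp\Delta$.

If $X$ is Gorenstein but possibly not normal, we apply this to its normalization,
with $\Delta$ the conductor. We get $\pi:Y\to X$ and an effective integral
divisor $E$ with $\OO_Y(K_Y+E)=\pi^*\omega_X$. Here $\pi(\Supp E)$ is the set
$N$ of Theorem \ref{lef}.
\end{nr}

\begin{nr}\label{program}\textbf{Mori programs.}
Let $Y$ be $\Q$-factorial and projective, and let $E$ be a non-zero effective
$\Q$-divisor. A \emph{Mori program for $-E$} is a sequence
\begin{equation}\label{mp}
Y=Y_0\dashrightarrow Y_1\dashrightarrow\cdots\dashrightarrow Y_k
\xrightarrow{\ \psi\ }B
\end{equation}
of the following kind. Let $E_i$ be the transform of $E$ on $Y_i$. Each $Y_i$ has
an extremal ray $Q_i$ with $E_i\cdot Q_i>0$, whose contraction $\varphi_i$ is as
in (F1). For $i<k$ the next map is $\varphi_i$, if this is divisorial, or its
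flip. The map $\psi=\varphi_k$ is of fiber type.

Put $U_0=Y$ and $U_{i+1}=U_i\smallsetminus\Exc(\varphi_i)$. We regard $U_i$ as an
open subset both of $Y$ and of $Y_i$. Every non-trivial fiber of $\varphi_i$
meets a component of $E_i$ which is not contracted, and flipped curves lie in
$\Supp E_{i+1}$. By induction, $Y_i\smallsetminus U_i$ is contained in
$\Supp E_i$ and has codimension at least two. If a curve $C\subset Y_i$ meets
$U_i$, we call $\tilde C$ its transform in $Y$.
\end{nr}

The next lemma is Casagrande's count \cite{Cas}, restricted to a subspace of
divisor classes.

\begin{lem}\label{count}
Let $W\subseteq\Nu(Y)$ be a subspace of classes trivial on $\Supp E$. Then at
least $\dim W-1$ of the indices $i<k$ in \eqref{mp} have the following
properties:
\begin{enumerate}
\item $\varphi_i$ is finite on $\Supp E_i$, and its fibers have dimension at
most one;
\item if $C$ is contracted by $\varphi_i$, then $w\cdot\tilde C\neq0$ for some
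$w\in W$.
\end{enumerate}
\end{lem}

We call such indices \emph{special}.

\begin{proof}
Set $W_0=W$. For $i<k$, the classes of $W_i\cap Q_i^\perp$ come from the target
of $\varphi_i$. Let $W_{i+1}$ consist of their pull-backs to $Y_{i+1}$. Since
$E_{i+1}$ maps into $\varphi_i(\Supp E_i)$, induction shows that $W_i$ is trivial
on $\Supp E_i$. A class of $W_i$ and the corresponding class of $W$ have the same
pull-back to a common resolution.

A class of $W_k\cap Q_k^\perp$ comes from $B$ and is trivial on $\Supp E_k$,
which maps onto $B$. Hence it is zero, and $\dim W_k\leq1$. So there are at least
$\dim W-1$ indices $i<k$ with $W_i\not\subseteq Q_i^\perp$.

For such an index, no curve of $Q_i$ lies in $\Supp E_i$. As $E_i$ is
$\varphi_i$-ample, this gives (1). Every curve $C$ of $Q_i$ therefore meets
$U_i$, and (2) follows by computing on a common resolution.
\end{proof}

\begin{lem}[{\cite[Lemma 1.1]{Ish}}]\label{ishii}
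Let $\varphi$ be an elementary birational $K$-negative contraction of a
projective variety with canonical singularities, with fibers of dimension at
most one. If an irreducible curve $C$ contracted by $\varphi$ meets the
Gorenstein locus, then $-K\cdot C\leq1$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{lef}]
Let $\OO_X(H)=\omega_X^{-1}$, and take $Y$ and $E\neq0$ as in \ref{model}. Then
$K_Y+H\sim-E$, so $K_Y$ is Cartier outside $\Supp E$. For $m\gg0$ and a general
$A\in|mH|$, the pair $(Y,\frac1mA)$ is terminal. By \cite{BCHM} we can run a
$(K_Y+\frac1mA)$-minimal model program ending with a contraction of fiber type.
This is a Mori program for $-E$. It does not contract the big divisor $A$, so all
the $Y_i$ are terminal.

Let $W$ be the pull-back of the space of classes on $X$ trivial on $N$. By Lemma
\ref{count}, it suffices to show that no index is special. Suppose that $i$ is
special, and let $C$ be an irreducible curve of $Q_i$. By property (2), $\pi$
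does not contract $\tilde C$, so $H\cdot\tilde C\geq1$. A general member of
$|mH|$ meets $\tilde C$ only inside $U_i$. Hence the transform $H_i$ of $H$ has
$H_i\cdot C\geq H\cdot\tilde C$, and
\[
-K_{Y_i}\cdot C=H_i\cdot C+E_i\cdot C>1 .
\]
But $C\not\subseteq\Supp E_i$, so $C$ meets the Gorenstein locus. This
contradicts Lemma \ref{ishii}.
\end{proof}

\section{Preliminary results}\label{s2}

In \ref{ss1} and \ref{ss2}, $X$ is a Gorenstein Fano threefold with canonical
singularities, and $H=-K_X$. We write $V$ for $\Nu(X)$, and also for its
pull-back to any crepant model. Crepant models of $X$ are Gorenstein, and they
are Mori dream spaces by \cite[Corollary 1.3.2]{BCHM}.

\subsection{Anticanonical sections}\label{ss1}

\begin{lem}\label{base}
If $|H|$ has base points, then $\rho_X\leq10$.
\end{lem}

\begin{proof}
By the main theorem of \cite{JR1}, one of the following holds:
\begin{enumerate}
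\item $X$ is a complete intersection in $\PP(1^4,2,3)$;
\item $X$ is the blow-up of a sextic in $\PP(1^3,2,3)$ along an irreducible
complete intersection curve;
\item $X$ is the product of $\PP^1$ and a Du Val del Pezzo surface;
\item $H^3=2m-2$ with $m\geq3$, and $|H|$ maps $X$ rationally onto the cone over
a rational normal curve of degree $m$.
\end{enumerate}
A weighted complete intersection threefold has $b_2=1$, so the first three cases
are clear.

In the last case, the lines of the cone define a pencil $|M|$ without fixed
components on a terminalization $T$ of $X$. We have $H\sim mM+Z$ with $Z\geq0$.
The steps of an $M$-minimal model program are small, so they are flops by (F3).
We may thus assume that $M$ is nef. By (F2) all intersection numbers are
integers. From $0<mH^2\cdot M\leq2m-2$ we get $H^2\cdot M=1$. Then
$mH\cdot M^2\leq H^2\cdot M$ gives $H\cdot M^2=0$. Since $H$ is big and $M$ is
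nef, it follows that $M^2\equiv0$. So the pencil defines a morphism $T\to\PP^1$.

Because $H^2\cdot M=1$, each fiber has exactly one component which is not
exceptional over $X$. The general fiber is a smooth weak del Pezzo surface of
degree one, so it is rational, of Picard number $9$. A class of $V$ which is
trivial on it is a combination of components of fibers. Pushing forward to $X$,
we see that this class is a multiple of the image of $M$. Hence
$\rho_X\leq 9+1$.
\end{proof}

Let $e(X)$ be the number of crepant divisors whose center on $X$ is a curve.

\begin{pro}\label{k3}
If $|H|$ is base point free, then $\rk\Cl(X)+e(X)\leq19$.
\end{pro}

\begin{proof}
A general $S\in|H|$ is a K3 surface with Du Val singularities. Its preimage
$\tilde S$ in a terminalization is its minimal resolution, and contains at least
$e(X)$ exceptional curves. The restriction $\Cl(X)\to\Cl(S)$ is injective, by the
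Lefschetz theorem for a general member of an ample and free system on a normal
threefold \cite[Theorem 1]{RS}. Thus $\rk\Cl(X)+e(X)\leq\rho_{\tilde S}$, and we
have to show that $\rho_{\tilde S}\neq20$ for very general $S$.

Assume the contrary. Over a dense open subset of $|H|$, the transcendental
lattices then form a variation of Hodge structure of rank two, with types $(2,0)$
and $(0,2)$. By Griffiths transversality, $H^{2,0}$ and $H^{0,2}$ are local
subsystems of $H^2(S,\mathbb{C})$. Neither is constant. Indeed the total space of
the family is birational to a projective bundle over $X$, so its smooth
compactifications have no holomorphic two-forms, and the global invariant cycle
theorem applies.

Recall that the Radon transform is an equivalence between perverse sheaves on a
projective space $\PP$ and on its dual, both taken modulo constant sheaves
(\cite{Bry}, \cite[Chapter IV]{KW}). Hence, for a simple complex perverse sheaf
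$\mathcal{P}$ on $\PP$, the local system
$h\mapsto\mathbb{H}^{-1}(h,\mathcal{P}|_h)$ on general hyperplanes has at most
one non-constant composition factor.

The finite morphism $\phi:X\to\PP$ given by $|H|$ restricts to the canonical map
of a general curve section. So it has degree one or two onto its image. In the
first case $\phi_*IC_X$ is simple. In the second it is the sum of two simple
perverse sheaves, the eigensheaves of the covering involution. The local system
attached to $\phi_*IC_X$ is $IH^2(S,\mathbb{C})=H^2(S,\mathbb{C})$. The conjugate
lines $H^{2,0}$ and $H^{0,2}$ lie in the same eigenspace, so in both cases one
simple sheaf gives two non-constant factors. This is a contradiction.
\end{proof}

\subsection{Mori programs on crepant models}\label{ss2}

The following fact is well known.

\begin{lem}\label{fiber}
Let $\sigma:Y'\to Z$ be a projective birational morphism of normal varieties,
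with fibers of dimension at most one. Assume that $Y'$ is Gorenstein and
canonical, and that $-K_{Y'}$ is $\sigma$-ample. Then every non-trivial reduced
fiber $f$ is isomorphic to $\PP^1$, and $-K_{Y'}\cdot f=1$.
\end{lem}

\begin{proof}
We have $R^1\sigma_*\omega_{Y'}=0$, and $R^2\sigma_*$ vanishes on coherent
sheaves. So $H^1(f,\omega_{Y'}|_f)=0$, and
$0\leq\chi(\OO_f)+K_{Y'}\cdot f\leq1+K_{Y'}\cdot f$. Thus $f$ has degree one,
hence is irreducible, and $\chi(\OO_f)=1$.
\end{proof}

The disjointness argument in the next proof is that of \cite{Cas} and \cite{DN1}.

\begin{pro}\label{loci}
Let $\pi:Y\to X$ be a crepant model, and $D\subset Y$ a prime divisor such that
$-D$ is $\pi$-nef. Then there are
\[
s\geq\codim\N(\pi(D),X)-1
\]
pairwise disjoint subvarieties $P_1,\dots,P_s$ of $Y$. Each of them meets $D$, is
not contained in $D$, and is either a surface or a singular curve of $Y$.
Moreover each $P=P_j$ is of one of the following types.
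\begin{enumerate}
\item[(I)] $P$ contains a singular curve of $Y$ which is not contracted by $\pi$.
\item[(II)] $P$ is a surface containing no such curve. There is a morphism
$\sigma$ from $P$ onto a curve, whose reduced fibers $f$ are smooth rational
curves, such that:
\begin{enumerate}
\item $H\cdot f=1$, $D\cdot f>0$, and no fiber lies in $D$;
\item a class of $\Nu(Y)$ of degree zero on $f$ restricts to $P$ as a pull-back
from $\sigma(P)$;
\item $a:=-1/(P\cdot f)$ is a positive integer, and $aP$ is Cartier.
\end{enumerate}
\end{enumerate}
\end{pro}

\begin{proof}
The cone of curves of $Y$ is polyhedral, so $H-tD$ is nef for small $t>0$. Run a
Mori program \eqref{mp} for $-D$ with scaling of $H$. Its rays satisfy
$(-K_{Y_i}-t_iD_i)\cdot Q_i=0$, with $0<t_0\leq t_1\leq\cdots$. So they are
$K$-negative, and every $Y_i$ is canonical.

Apply Lemma \ref{count} to the space of classes of $V$ trivial on $D$. Let $i$ be
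special and let $C$ be an irreducible curve of $Q_i$. Then $C$ meets $U_i$, which
is Gorenstein, and $\tilde C$ is not contracted by $\pi$. A $K$-negative step
does not decrease the anticanonical degree of a curve not contained in its
exceptional locus. It increases the degree strictly if the curve meets that
locus. Together with Lemma \ref{ishii}, this gives
\[
1\leq H\cdot\tilde C\leq-K_{Y_i}\cdot C\leq1,
\]
and therefore $C\subset U_i$. So $\Exc(\varphi_i)\subset U_i$, and we can view it
as a closed subset of $Y$. It is disjoint from $U_{i+1}$. Hence the sets obtained
from different special indices are disjoint.

Suppose that $\varphi_i$ is small. A terminalization of $Y_i$ has a $K$-negative
extremal ray over the target of $\varphi_i$. The curves of this ray map onto
curves of $\Exc(\varphi_i)$, so they lie in the Gorenstein locus. By (F3) they
cover a divisor. This is a crepant divisor whose center is a curve $P$ of
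$\Exc(\varphi_i)$. Thus $P$ is a singular curve, of type (I).

Suppose that $\varphi_i$ is divisorial, and let $P=\Exc(\varphi_i)$. Assume that
$P$ is not of type (I), and let $\sigma$ be the restriction of $\varphi_i$. Lemma
\ref{fiber} describes the fibers, (a) is clear, and (b) follows from (F1). We
have $K_{Y_i}=\varphi_i^*K_{Y_{i+1}}+aP$. So for (c) it is enough to show that
$K_{Y_{i+1}}$ is Cartier at each point $z\in\sigma(P)$.

Let $r$ be the index at $z$, and $f$ the reduced fiber over $z$. A canonical
threefold is Gorenstein outside a finite set. Hence the index one cover $Z'\to Z$
of a small neighborhood of $z$ is \'etale away from $z$, and has a single point
$z'$ over $z$. Let $Y'$ be the normalization of $\varphi_i^{-1}(Z)$ in the
function field of $Z'$. It is \'etale over the complement of $f$, so it is
Gorenstein and canonical \cite[Proposition 5.20]{KM}. By Lemma \ref{fiber}, the
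reduced fiber of $Y'\to Z'$ over $z'$ has anticanonical degree one.

This fiber is the preimage of $f$. Since $P$ is not of type (I), $Y$ is smooth at
a general point of $f$. By purity the cover is \'etale there, so the preimage has
degree $r$. We conclude that $r=1$.
\end{proof}

Let $\tau(X)$ be the Picard number of a terminalization of $X$. The following is
our reduction step.

\begin{pro}\label{move}
In Proposition \ref{loci}, suppose that $P$ is of type \textup{(II)}, that
$P^2\cdot D\geq0$, and that $[P]\notin V$. Then there is a Gorenstein Fano
threefold $X_1$ with canonical singularities such that $\rho_{X_1}\geq\rho_X$ and
$\tau(X_1)<\tau(X)$.
\end{pro}

\begin{proof}
Let $L=H+aP$, which is a big Cartier divisor with $L\cdot f=0$. The one-cycle
$\Gamma=P\cdot D$ is effective and non-zero, and by (a) all its components
dominate $\sigma(P)$. We have
\begin{equation}\label{LG}
L\cdot\Gamma=H\cdot\Gamma+aP^2\cdot D\geq0 .
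\end{equation}
By (b), $L$ is nef on $P$, hence nef. The base point free theorem gives a
birational contraction $\pi_1:Y\to X_1$ with $L=\pi_1^*H_1$ and $H_1$ ample and
Cartier. The divisor $P$ is exceptional for $\pi_1$. Therefore
$-K_{X_1}\sim H_1$ and $K_Y=\pi_1^*K_{X_1}+aP$.

It follows that $X_1$ is a canonical Gorenstein Fano threefold. Moreover a divisor
of discrepancy zero for $X_1$ has discrepancy zero for $Y$, and is different from
$P$. So the map between terminalizations of $X$ and $X_1$ extracts no divisor and
contracts $P$. This gives $\tau(X_1)<\tau(X)$.

For $w\in V$ put $w'=w+a(w\cdot f)[P]$. The map $w\mapsto w'$ is injective,
because $[P]\notin V$. By (F1), it remains to check that $w'\cdot C=0$ for every
irreducible curve $C$ with $L\cdot C=0$.

If $C\not\subseteq P$, then $H\cdot C=P\cdot C=0$, and $w'\cdot C=0$. If $C$ is a
fiber of $\sigma$, then $w'\cdot C=0$ by the definition of $a$. Finally, suppose
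that $C\subset P$ dominates $\sigma(P)$. Then $L\cdot\Gamma=0$ by (b), so
$H\cdot\Gamma=P\cdot\Gamma=0$ by \eqref{LG}. Thus $w'\cdot\Gamma=0$, and (b)
applied to $w'$ gives $w'\cdot C=0$.
\end{proof}

\subsection{Two kinds of Mori fiber spaces}

We now consider triples $(Y,H,E)$ such that
\begin{equation}\label{triple}
\begin{array}{c}
\text{$Y$ is a $\Q$-factorial terminal projective threefold,}\\
\text{$H$ is a nef and big Cartier divisor,}\\
\text{$E$ is a non-zero effective $\Q$-divisor, and $K_Y+H+E\sim_\Q0$.}
\end{array}
\end{equation}

\begin{lem}\label{scroll}
Let $(Y,H,E)$ satisfy \eqref{triple}. Let $\psi:Y\to B$ be an elementary
contraction onto a surface, whose general fiber $\ell$ is a smooth rational curve
with $H\cdot\ell=1$. Then $\dim V(Y,H)\leq10$.
\end{lem}

\begin{proof}
Since $Y$ is $\Q$-factorial and $\psi$ is elementary, $\psi$ is equidimensional.
An equidimensional projective morphism of normal varieties, with a relatively
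ample line bundle and general fiber $(\PP^1,\OO(1))$, is a projective bundle
\cite[Proposition 4.10]{AD}. So $Y=\PP(\mathcal{E})$, with tautological divisor
$H$. As $Y$ has isolated singularities, $B$ is smooth. Put
$V_B=\{v\in\Nu(B)\mid\psi^*v\in V(Y,H)\}$. We must show that $\dim V_B\leq9$.

Write $E=E_h+\psi^*G$, where $G\geq0$ and all components of $E_h$ dominate $B$.
Put $L=\psi_*(H\cdot E_h)$. From $E\equiv H-\psi^*(K_B+\det\mathcal{E})$ and
$\psi_*(H^2)=\det\mathcal{E}$ we get $K_B+L+G\equiv0$.

For an irreducible curve $C\subset B$, the cycle $E_h\cdot\psi^*C$ is effective.
It has degree one over $C$, and its $H$-degree is $L\cdot C$. So $L$ is nef, and
if $L\cdot C=0$ then some curve of $H$-degree zero dominates $C$. Suppose next
that $C$ is rational. On its normalization $\mathcal{E}$ splits as
$\OO(c)\oplus\OO(c')$ with $0\leq c\leq c'$, and $L\cdot C\geq c$. If
$L\cdot C<1$, then $c=0$, and again a curve of $H$-degree zero dominates $C$.
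Therefore:
\begin{equation}\label{VB}
\begin{array}{c}
\text{$V_B$ vanishes on every curve with $L\cdot C=0$,}\\
\text{and on every rational curve with $L\cdot C<1$.}
\end{array}
\end{equation}

If $G\neq0$, there is an extremal ray on which $K_B+L$, hence $K_B$, is negative.
If it is of fiber type, then $\rho_B\leq2$. Otherwise it is spanned by a
$(-1)$-curve with $L\cdot C<1$, which we contract. The space $V_B$ descends. The
image of $L$ has degree on each curve at least that of $L$ on its strict
transform. So it is nef, and \eqref{VB} still holds. Repeating this, we may
assume that $G=0$, so that $-K_B\equiv L$ is nef.

If $L\equiv0$, then $V_B=0$. Otherwise $B$ is birationally ruled and
$K_B^2\geq0$. If $B$ is irrational this forces $\rho_B=2$. If $B$ is rational,
then $\rho_B=10-K_B^2$. When $K_B^2=0$, Riemann--Roch gives a member of $|-K_B|$,
and $V_B$ vanishes on its components. In every case $\dim V_B\leq9$.
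\end{proof}

\begin{lem}\label{veronese}
Let $(Y,H,E)$ satisfy \eqref{triple}. Let $\psi:Y\to B$ be an elementary
contraction onto a curve of genus $g$, whose general fiber $F$ satisfies
$(F,H|_F)\cong(\PP^2,\OO(2))$. Then $H^2\cdot E\leq8-8g$.
\end{lem}

\begin{proof}
The divisor $A=K_Y+2H$ restricts to $\OO(1)$ on $F$. So $H\equiv2A+cF$ for some
$c\in\Q$, and $E\equiv H-A\equiv A+cF$. Hence
\[
H^2\cdot E=4(A^3+2c),\qquad A\cdot H^2=4(A^3+c).
\]
Let $\mathcal{A}=\psi_*\OO_Y(A)$, a vector bundle of rank three. The map
$\operatorname{Sym}^m\mathcal{A}\to\psi_*\OO_Y(mA)$ is generically an
isomorphism. Comparing degrees for large and divisible $m$, we get
$\deg\mathcal{A}\leq A^3$.

Consider $p(t)=\chi(Y,tH)=\frac16H^3t^3-\frac14K_Y\cdot H^2t^2+\cdots$. By Serre
duality and relative Kawamata--Viehweg vanishing,
\[
p(0)=1-g,\qquad p(-1)=0,\qquad p(-2)=-\deg\mathcal{A}-3(1-g).
\]
For the middle equality, note that $\psi_*\OO_Y(K_Y+H)$ is torsion free of rank
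zero. On the other hand $p(0)-2p(-1)+p(-2)=p''(-1)=-\frac12A\cdot H^2$. Thus
\[
2A^3+2c=\deg\mathcal{A}+2-2g\leq A^3+2-2g,
\]
which is the required inequality.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s3}

Take $\pi:Y\to X$ and $E$ as in \ref{model}, so that $K_Y+H+E\sim_\Q0$. The proof
has two independent parts. If $E\neq0$ we use adjunction theory, in the singular
form developed in \cite{And} and \cite{AT}, and follow the number $H^2\cdot E$
along a Mori program. If $E=0$ we play Proposition \ref{move} against Proposition
\ref{k3}.

\medskip
\noindent\textbf{First case: $E\neq0$.} The triple $(Y,H,E)$ satisfies
\eqref{triple}, and $\rho_X\leq\dim V(Y,H)$.

\begin{nr}\label{steps}\textbf{The birational steps.}
The divisor $K_Y+H$ is not nef, while $H$ is nef. So there is a $K_Y$-negative
extremal ray $Q$ with $(K_Y+H)\cdot Q<0$, that is, with $E\cdot Q>0$. Suppose
that its contraction $\varphi:Y\to Z$ is birational. Let $Y'$ be the result of
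the corresponding divisorial contraction or flip, and let $H'$, $E'$ be the
transforms of $H$, $E$. Note that $E'\neq0$.

If $H\cdot Q=0$, then $H$ and $H'$ are pull-backs of one nef Cartier divisor on
$Z$. The classes of $V(Y,H)$ also come from $Z$. So $(Y',H',E')$ satisfies
\eqref{triple}, the space $V(Y,H)$ embeds in $V(Y',H')$, and
$H'^2\cdot E'=H^2\cdot E$.

If $H\cdot Q>0$, we use \cite[Theorem 1.1]{AT}. It says that on a $\Q$-factorial
terminal threefold, a birational extremal contraction which is negative for $K$
plus an ample Cartier divisor is the blow-up of a smooth point with weights
$(1,1,b)$. We apply it to the sum of $H$ and the pull-back of a sufficiently
ample divisor. Thus $H'$ is Cartier. If $G$ is the exceptional divisor, then
$G^3=1/b$ and
\[
H=\varphi^*H'-mG,\qquad E\equiv\varphi^*E'-(b+1-m)G
\]
for an integer $m$ with $1\leq m\leq b$. For each curve $C\subset Y'$ we have
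$H'\cdot C\geq H\cdot\tilde C$. So $(Y',H',E')$ satisfies \eqref{triple}, and
$V(Y,H)\cap Q^\perp$ embeds in $V(Y',H')$. Moreover
\[
H'^2\cdot E'-H^2\cdot E=\frac{m^2(b+1-m)}{b}\geq1 .
\]

Terminal threefold flips terminate, so we obtain a Mori program \eqref{mp} for
$-E$ in which every $(Y_i,H_i,E_i)$ satisfies \eqref{triple}. Let $r$ be the
number of indices $i<k$ with $H_i\cdot Q_i>0$. Since $H^2\cdot E\geq0$, we get
\begin{equation}\label{r}
\rho_X\leq\rho_{Y_k}+r\leq\rho_{Y_k}+H_k^2\cdot E_k .
\end{equation}
\end{nr}

\begin{nr}\label{ends}\textbf{The end of the program.}
On a general fiber $F$ of $\psi$ we have $-K_F\equiv\alpha H_k|_F$ with
$\alpha>1$. If $\dim F\leq2$, then $F$ is smooth, so it is $\PP^1$, $\PP^2$ or
$\PP^1\times\PP^1$. This leaves three possibilities:
\begin{enumerate}
\item[(i)] $B$ is a point;
\item[(ii)] $B$ is a curve and $(F,H_k|_F)\cong(\PP^2,\OO(2))$;
\item[(iii)] $\dim B\geq1$, and $(F,H_k|_F)$ is a line, a plane or a smooth
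quadric surface.
\end{enumerate}

In case (i), $Y_k$ is a $\Q$-factorial terminal Fano threefold of Picard number
one. Such a threefold has $(-K)^3\leq64$. This follows from \cite{Nam} and the
smooth classification in the Gorenstein case, and from \cite{Pro2} otherwise.
Hence
\[
H_k^2\cdot E_k=\frac{\alpha-1}{\alpha^3}(-K_{Y_k})^3\leq\frac{4}{27}\cdot64<10 .
\]
By \eqref{r} we get $\rho_X\leq10$. In case (ii), \eqref{r} and Lemma
\ref{veronese} give $\rho_X\leq2+8$.
\end{nr}

\begin{nr}\label{lines}\textbf{Case (iii).}
A general line $\ell$ of a general fiber $F$ avoids any given closed set of
codimension two, so it lies in $U_k$. Thus these lines form a covering family on
each $Y_i$, with $H_i\cdot\ell=1$. We claim that, for $i<k$, a class
$w\in V(Y_i,H_i)$ with $w\cdot\ell=0$ vanishes on $Q_i$.

This is clear if $H_i\cdot Q_i=0$. Otherwise let $G$ be the exceptional divisor,
so that $G\cdot\ell=0$. Let $Z$ be a limit of the curves $\ell$ which meets $G$.
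Since $H_i$ is nef and Cartier, $Z=Z_0+Z'$ with $Z_0$ irreducible,
$H_i\cdot Z_0=1$ and $H_i\cdot Z'=0$. As $G\cdot Z=0$, some component of $Z$ lies
in $G$. The divisor $H_i$ is ample on $G$, so this component is $Z_0$. Then
$w\cdot Z_0=w\cdot Z=0$, which proves the claim.

It follows that $V(Y,H)\cap\ell^\perp$ embeds in $V(Y_k,H_k)\cap\ell^\perp$.
Therefore $\rho_X\leq\dim V(Y_k,H_k)$. This is at most $2$ if $B$ is a curve, and
at most $10$ by Lemma \ref{scroll} if $B$ is a surface. The first case is
complete.
\end{nr}

\medskip
\noindent\textbf{Second case: $E=0$.} Now $\Delta=0$, the threefold $X$ is
canonical, and $K_X+H$ is a torsion class. The associated cyclic cover is \'etale
in codimension one. It is a canonical Gorenstein Fano threefold of Picard number
at least $\rho_X$. So it is enough to treat canonical Gorenstein Fano threefolds.

Assume that one of them has Picard number at least $11$. Choose such an $X$ with
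$\tau(X)$ minimal, and put $H=-K_X$. By Lemma \ref{base}, $|H|$ is free. By
\cite{Nam}, \cite{JR2} and \cite{MM}, $X$ is not terminal, so it has a crepant
divisor.

For every crepant divisor $D_0$ there is a crepant model $\pi:Y\to X$ whose only
exceptional divisor is $D_0$ \cite[Corollary 1.4.3]{BCHM}. A $(-D_0)$-minimal
model program over $X$ consists of flops, so we may assume that $-D_0$ is
$\pi$-nef. Let $d=\dim\pi(D_0)\in\{0,1\}$.

\begin{nr}\label{key}\textbf{A surface with class in $V$.}
\emph{Let $D\subset Y$ be a prime divisor such that $-D$ is $\pi$-nef and
$\dim\N(\pi(D),X)\leq d$. Then one of the subvarieties $P_j$ of Proposition
\ref{loci} is of type \textup{(II)} and has $[P_j]\in V$.}

Suppose not. Let $s_1$ and $s_2$ be the numbers of the $P_j$ of type (I) and
(II). Then
\begin{equation}\label{c1}
s_1+s_2\geq\rho_X-d-1 .
\end{equation}
By Proposition \ref{move} and the minimality of $\tau(X)$, each $P_j$ of type (II)
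has $P_j^2\cdot D<0$. These surfaces are disjoint. So they span a subspace of
$\Nu(Y)$ of dimension $s_2$ on which the form $A\mapsto A^2\cdot D$ is negative
definite. On $V$ the same form is non-negative, because each class of $V$
restricts to $D$ as a multiple of $H$. Hence
\begin{equation}\label{c2}
\rho_X+s_2\leq\rho_Y=\rk\Cl(X)+1 .
\end{equation}
Each $P_j$ of type (I) contains the center of a crepant divisor over $Y$, whose
center on $X$ is a curve. These divisors are distinct, and are different from
$D_0$. Hence
\begin{equation}\label{c3}
s_1+d\leq e(X).
\end{equation}
Adding \eqref{c2} and \eqref{c3}, and using \eqref{c1} and Proposition \ref{k3},
we get
\[
2\rho_X-1\leq\rk\Cl(X)+e(X)+1\leq20 .
\]
This contradicts $\rho_X\geq11$.
\end{nr}

\begin{nr}\label{nopoint}\textbf{Every crepant divisor lies over a curve.}
Apply \ref{key} with $D=D_0$, and let $P$ be the resulting surface. Since
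$[P]\in V$ and the fibers of $\pi$ are connected, $P$ is a union of fibers of
$\pi$. It meets $D_0$ and does not contain it. Thus $d=1$, and
$\pi(P\cap D_0)$ is finite.

The choice of $D_0$ was arbitrary, so no crepant divisor of $X$ lies over a
point. In particular $\pi$ contracts no singular curve of $Y$. From now on we fix
$D_0$, $Y$ and $P$.
\end{nr}

\begin{nr}\label{smooth}\textbf{$P$ is a smooth ruled surface in the smooth locus
of $Y$.}
The surface $P$ is of type (II), so by \ref{nopoint} it contains no singular
curve at all. A general fiber $f$ then lies in the smooth locus, and $P\cdot f$
is an integer. By Proposition \ref{loci}(c), $P\cdot f=-1$ and $P$ is Cartier. In
particular $P$ is Cohen--Macaulay.

The curves of $P\cap D_0$ dominate $\sigma(P)$ and are contracted by $\pi$. By
Proposition \ref{loci}(b), a class of $V$ of degree zero on $f$ is therefore
trivial on $P$. So
\begin{equation}\label{rankone}
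w|_P\equiv(w\cdot f)\,H|_P\qquad\text{for every }w\in V .
\end{equation}
In particular $L=H+P$ is trivial on $P$. It is nef and big, and defines a
birational contraction $\pi_1$ which maps $P$ to a point. Both $-K_Y=H$ and
$-P-K_Y=2H-L$ are $\pi_1$-nef. Hence $R^1\pi_{1*}\OO_Y$ and
$R^2\pi_{1*}\OO_Y(-P)$ vanish, and $H^1(P,\OO_P)=0$.

The Stein factorization of $\sigma$ thus maps $P$ onto an integral curve of
arithmetic genus zero, that is, onto $\PP^1$. The fibers are Cohen--Macaulay and
have $H$-degree one, so they are reduced. Hence they are smooth, and $P$ is a
$\PP^1$-bundle over $\PP^1$. Since $P$ is a Cartier divisor, $Y$ is smooth along
$P$.
\end{nr}

\begin{nr}\textbf{Conclusion.}
The divisor $-P$ is $\pi$-nef, and $\dim\N(\pi(P),X)=1$ by \eqref{rankone}. So we
can apply Proposition \ref{loci} and \ref{key} with $D=P$. We get pairwise
disjoint subvarieties $P'_1,\dots,P'_s$ meeting $P$, with $s\geq\rho_X-2\geq9$,
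such that $P'_1$ is a surface with $[P'_1]\in V$.

By \ref{smooth}, no singular curve of $Y$ meets $P$. So every $P'_j$ is a
surface, and meets $P$ along a curve. By \eqref{rankone}, $P'_1|_P$ is
numerically a positive multiple of $H|_P$. Since $P'_2$ and $P'_3$ are disjoint
from $P'_1$, they meet $P$ along curves of $H$-degree zero.

Now $H|_P$ is nef, and it is big because $P\neq D_0$. On the ruled surface $P$
there is then at most one irreducible curve of $H$-degree zero. So $P'_2$ and
$P'_3$ meet, a contradiction. This proves Theorem \ref{main}. \qed
\end{nr}

\section{Complements}\label{s4}

\begin{proof}[Proof of Theorem \ref{gor}]
Let $\nu:X^\nu\to X$ be the normalization and $\Delta$ the conductor. Then
$-(K_{X^\nu}+\Delta)$ is an ample Cartier divisor. Since $\nu^*$ is injective on
$\Nu(X)$, Theorem \ref{main} gives $\rho_X\leq\rho_{X^\nu}\leq10$.

Assume now that $X$ is normal and not canonical, and put $H=-K_X$. We are in the
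first case of Section \ref{s3}, and $N=\pi(\Supp E)$ has dimension at most one.
We go through the possibilities of \ref{ends}.

In case (iii), let $S$ be a component of $E$ whose transform dominates $B$. Take a
class on $X$ which is trivial on $\pi(S)$ and has degree zero on $\ell$. By
\ref{lines} it descends to $Y_k$, and then to $B$. Being trivial on $S$, it is
zero. As $\pi(S)$ is a point or an irreducible curve, $\rho_X\leq2$. In case (ii)
with $g\geq1$, the same bound follows from \eqref{r} and Lemma \ref{veronese}.

In the remaining cases $\chi(\OO_Y)=\chi(\OO_{Y_k})=1$. Give $N$ the scheme
structure defined by the ideal $\pi_*\OO_Y(-E)=\pi_*\omega_Y\otimes\OO_X(H)$. By
Kawamata--Viehweg vanishing this ideal has no cohomology. So $h^0(\OO_N)=1$ and
$\chi(\OO_X)=\chi(\OO_N)\leq1$. Serre duality gives
\[
\chi(\OO_N(-H))=\chi(\omega_X)-\chi(\omega_Y)=1-\chi(\OO_X).
\]
The $H$-degree of the one-cycle of $N$ is therefore
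$\chi(\OO_N)-\chi(\OO_N(-H))=2\chi(\OO_X)-1\leq1$. Thus $N$ contains at most one
irreducible curve, and $\rho_X\leq2$ by Theorem \ref{lef}.

The first bound is attained in the smooth case. The second is attained by the
product of $\PP^1$ and the cone over a smooth plane cubic.
\end{proof}

\begin{ex}\label{example}
Fix $n\geq4$ and $m\geq1$. We construct a Gorenstein Fano $n$-fold $X$ with
$\rho_X>m$, which is normal if $n\geq5$.

Choose distinct points $v_1,\dots,v_m\in\PP^{n-2}$. For $d\gg0$, let
$h(x_0,\dots,x_{n-2})$ be a general form of degree $d$ vanishing to order $n-1$
at these points. By Bertini's theorem, the hypersurface $\{h=0\}$ is irreducible,
has ordinary $(n-1)$-fold points at the $v_j$, and is smooth elsewhere. Put
$c=d-n+1$; we may assume that $c\geq m$. Add three variables of weight $c$ and
consider
\[
X_0=\{h=0\}\subset\PP(1^{n-1},c,c,c).
\]
This is an integral Cohen--Macaulay $n$-fold. The sheaf $\OO(c)$ is a very ample
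line bundle, whose class we call $A$. By adjunction
$\omega_{X_0}=\OO(d-(n-1)-3c)=\OO(-2c)$.

The ambient space is smooth of dimension $n+1$ at the points $q_j=(v_j;0,0,0)$,
and $X_0$ has multiplicity $n-1$ there. Let $X$ be the blow-up of $X_0$ at
$q_1,\dots,q_m$, with exceptional Cartier divisors $G_1,\dots,G_m$. Near $G_j$,
the variety $X$ is a hypersurface in a smooth variety. So $X$ is Gorenstein, and
adjunction gives
\[
-K_X=2A-\sum_j G_j=A+\Big(A-\sum_j G_j\Big).
\]
Since $c\geq m$, the ideal of $\{q_1,\dots,q_m\}$ is generated by sections of
$A$. Both summands are therefore globally generated, and no curve has degree zero
on both. Thus $-K_X$ is ample. The classes $A,G_1,\dots,G_m$ are independent, so
$\rho_X>m$.

If $n\geq5$, the singular locus of $X_0$ has codimension at least two. The $G_j$
are reduced Cartier divisors, so $X$ is smooth at their generic points. Hence $X$
is normal.
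\end{ex}

\begin{rmk}
In Theorem \ref{main} it is not enough that $2H$ be Cartier. Let $S$ be any smooth
projective surface, $A$ an ample divisor on $S$, and
$p:X=\PP(\OO_S\oplus\OO_S(mA))\to S$. Let $\Sigma$ be the section with normal
bundle $\OO_S(-mA)$. The $\Q$-divisor $H=\frac12(\Sigma+(m+1)p^*A)$ is ample, and
\[
-K_X-H\sim_\Q\tfrac32\Sigma+p^*\big(\tfrac{m-1}{2}A-K_S\big)
\]
is $\Q$-effective for $m\gg0$. But $\rho_X=\rho_S+1$ is arbitrarily large.
\end{rmk}

\begin{rmk}
We leave two questions open. We do not know whether the Picard number of
\emph{normal} Gorenstein Fano fourfolds is bounded. Nor do we prove the bound
$10$ for non-Gorenstein Fano threefolds with terminal or canonical singularities:
Proposition \ref{loci} needs every curve to have anticanonical degree at least
one. For log terminal singularities that bound is false, by an example in
\cite{DN1}.
\end{rmk}

\end{document}
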